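# Supersolid Droplet Crystals of Bosons with Divergent, Positive-Definite Interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a three-dimensional Bose system with a nonnegative, integrable pair potential can have a supersolid ground state, even though the potential diverges at the origin and has a strictly positive Fourier transform. The interaction consists of the soft-sphere barrier, a narrow inner core of arbitrary strength, and an explicit, arbitrarily weak anisotropic tail. In the thermodynamic limit at fixed interaction, the exact ground state is a face-centred cubic droplet crystal with a finite condensate fraction. Neither a bounded core nor a negative Fourier component is therefore necessary for supersolidity.

## 1 Introduction

The simplest model of a supersolid in continuous space is an assembly of bosons whose mutual repulsion levels off at short distance. Quantum Monte Carlo simulations show that such particles gather into droplets, that the droplets form a lattice, and that exchanges between droplets make the whole crystal phase coherent [1,2].

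Reviewing these results, Boninsegni [3] discussed two conditions on the interaction. The first is that the core be soft: a potential that diverges at the origin, even as slowly as the Yukawa potential, was argued not to support the phase. The second, conjectured by Rossi *et al.* [4] to be necessary, is that the Fourier transform of the potential be negative somewhere. It is the quantum counterpart of the clustering criterion of Likos *et al.* [5].

The Fourier condition has since gained support. Simulations of Gaussian-core bosons, whose potential is positive-definite, find no supersolid [6]. In Gross–Pitaevskii theory the condition is a theorem. Lewin and Nam [7] showed that the uniform state ceases to be a ground state at high density if and only if the Fourier transform changes sign, although they could not prove that a periodic state replaces it.

On the other hand, later simulations of up to 576 soft disks [8] found the supersolid insensitive to a high but very narrow inner barrier. It was suggested there that the phase might survive a narrow core of arbitrary strength, which would undermine the Fourier condition, but the question was left open.

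Mean-field theory cannot decide this question, because it misses the short-range correlations by which particles avoid a core. One must work with the many-body ground state in arbitrarily large volumes. In that setting, a proof of Bose–Einstein condensation (BEC) has recently been given for dilute hard spheres [9], a regime in which no crystal is expected. Can BEC and crystalline order be proved to coexist for a potential that violates both conditions?

## 2 A different scenario: a narrow core inside a soft sphere

We set $\hbar$, the mass and the soft-core radius equal to one. The particles occupy a periodic cube $\Lambda$ of side $L$, with Hamiltonian

$$H_N=-\frac12\sum_i\nabla_i^2+\mathcal V(X),\qquad \mathcal V(X)=\sum_{i<j}v_L(x_i-x_j).$$

The subscript $L$ denotes a sum over periodic images. Let $E_N$ be the lowest eigenvalue. A *ground state* at chemical potential $\mu$ is the lowest eigenfunction $\Psi$ of $H_N$, for any $N$ attaining

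$$\Omega=\min_N\,(E_N-\mu N).$$

For the potentials below, $\Psi$ is positive, nondegenerate and translation invariant. Moreover $E_N$ is the bottom of the spectrum even without Bose symmetry, so trial functions need not be symmetrized.

The potential is

$$v=\lambda\,(w+u)+V, \tag{1}$$

where $w(x)=1$ for $|x|<1$ and $w(x)=0$ otherwise. The inner core $V\ge0$ is even and square integrable. We call it *$\varepsilon$-narrow* if

$$V(x)\le\varepsilon\,(1+|x|)^{-5}\qquad\text{for }|x|\ge\varepsilon. \tag{2}$$

Its strength for $|x|<\varepsilon$ is unrestricted.

To define the tail $u$, let $\mathcal L$ be the face-centred cubic (fcc) lattice with nearest-neighbour distance $d=1+2\mu^{-1/3}$. Its reciprocal lattice has the basis $G_1,G_2,G_3$, given by $(\sqrt2\pi/d)(-1,1,1)$ and its cyclic permutations. Let $g_r$ be the normalized Gaussian of variance $r^2$ per coordinate, and let $J_r=g_r*g_r$. For $s\ge2^8$, set $s_j=s^{2^j}$ and

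$$u(x)=\sum_{j\ge1}t_j\,J_{s_j}(x)\sum_{a=1}^3(1-\cos G_a\cdot x),\qquad t_j=\delta\,(s_1/s_j)^{1/16}. \tag{3}$$

Then $\sum_jt_j\le2\delta$, so that $0\le u\le12\delta$ and $\int u\le12\delta$. Also $u=O(|x|^{-3-1/16})$. There is no external potential. We take commensurate boxes, $L\in\sqrt2\,d\,\mathbb N$.

The one-body density matrix and the number of condensed particles are

$$\gamma(x,y)=N\int\Psi(x,X)\Psi(y,X)\,dX,\qquad N_0=L^{-3}\iint\gamma(x,y)\,dx\,dy.$$

**Theorem.** *Let $0<\delta,\eta<1$. Take $\mu$ large enough, and then $s$ large enough. There is $c_0>0$ such that, for each sufficiently small $\lambda>0$, one can find $\varepsilon>0$ with the following property. For every $\varepsilon$-narrow core and all large $L$, every ground state satisfies*

$$\Big|\frac{\lambda N}{\sqrt2\,\mu L^3}-1\Big|\le\eta, \tag{A}$$

$$\Big\langle\Big|\frac1N\sum_ie^{iG_a\cdot x_i}\Big|\Big\rangle\ge1-\eta\qquad(a=1,2,3), \tag{B}$$

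$$N_0\ge c_0N. \tag{C}$$

By (B), the structure factor has Bragg peaks of height at least $(1-\eta)^2N$. Any configuration can be translated so that the three sums in (B) are nonnegative. Since $\sum_a(1-\cos G_a\cdot x)$ is comparable to $\mathrm{dist}(x,\mathcal L)^2$, the particles then lie at mean square distance $O(\eta)$ from one rigid fcc lattice spanning the box. By (A), there are about $\mu/\lambda$ particles per site. The state is thus a droplet crystal, and by (C) it is supersolid in the sense of coexisting diagonal and off-diagonal long-range order.

Sections 2.1–2.6 contain the proof. In Sec. 2.7 we choose $V$ so that $v$ is divergent and positive-definite.

We assume throughout that $\varepsilon\le\lambda\le1$, and write $\mathbb E$ for expectation. Constants $C$ never depend on $\lambda$, $V$ or $L$. They are absolute in Sec. 2.1, may depend on $\mu$ in Secs. 2.2 and 2.3, and may also depend on $s$ afterwards.

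### 2.1 Classical droplets

The link between soft spheres and sphere packing is known from mean-field theory [10]. We need a many-body version of it.

Place $K=\lfloor\mu/\lambda\rfloor$ particles in a ball of radius $\mu^{-1/3}$. In three dimensions, smooth compactly supported functions vanishing near the sets $x_i=x_j$ are dense in $H^1_0$. We can therefore choose such a wave function with kinetic energy at most $CK\mu^{2/3}$. For $\varepsilon$ small, depending on $\lambda$ and $\mu$, it keeps all particles more than $\varepsilon$ apart.

Put a copy of this droplet on each site of any subset of $\mathcal L$ in $\Lambda$. Different droplets do not interact through $w$. For every pair of particles, $1-\cos G_a\cdot(x_i-x_j)\le C\mu^{-2/3}$. The mean of $H-\mu N$ per droplet is therefore at most

$$\tfrac12\lambda K^2-\mu K+CK\mu^{2/3}+C\lambda K^2\mu^{-2/3}+C\varepsilon K^2\le-\frac{\mu^2}{2\lambda}\,(1-C\mu^{-1/3}) \tag{4}$$

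for small $\varepsilon$. Filling all $\sqrt2L^3/d^3$ sites gives

$$\Omega\le-\frac{\mu^2L^3}{\sqrt2\,\lambda}\,(1-C\mu^{-1/3}).$$

For a lower bound, join two particles by an edge if their distance is less than one. By Hales' theorem [11], a packing of spheres of unit diameter has at most $\sqrt2$ centres per unit volume. This graph thus has no independent set larger than $\sqrt2L^3$. By Turán's theorem [12], it has at least $N^2/(2\sqrt2L^3)-N/2$ edges. Hence the minimum defining $\Omega$ is attained, and

$$\Omega\ge\frac{\lambda N^2}{2\sqrt2L^3}-\Big(\mu+\frac\lambda2\Big)N+T,$$

where $T$ is the mean energy due to $\lambda u$. Completing the square and comparing the two bounds, we find

$$\Big|\frac{\lambda N}{\sqrt2\mu L^3}-1\Big|\le C\mu^{-1/6},\qquad T\le C\mu^{-1/3}\,\frac{\lambda N^2}{L^3}. \tag{5}$$

This proves (A).

Fix $a$, and measure crystalline order at scale $s_j$ by

$$O_j=\frac1N\,\mathbb E\int_\Lambda|m_j|,\qquad m_j(y)=\sum_ig_{s_j,L}(y-x_i)\,e^{iG_a\cdot x_i}.$$

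Let $\varrho\ge|m_1|$ be the same sum as $m_1$, without the phases. The corresponding term of (3) contributes the energy $\frac12\lambda\delta\int(\varrho^2-|m_1|^2)$, which is at least $\frac12\lambda\delta\int(\varrho-|m_1|)^2$. The Schwarz inequality gives $T\ge\lambda\delta N^2(1-O_1)^2/(2L^3)$, so that

$$O_1\ge1-C\delta^{-1/2}\mu^{-1/6}. \tag{6}$$

### 2.2 Density bounds and trial states

Let $\mathcal W$ be the measure on Brownian paths $\omega:[-1,1]\to\Lambda$, with Lebesgue measure for the starting point. Put $U(\omega,\omega')=\int_{-1}^1v_L(\omega(t)-\omega'(t))\,dt$. By the Feynman–Kac formula,

$$d\mathbb P=e^{2E_N}\,\Psi(\boldsymbol\omega(-1))\,\Psi(\boldsymbol\omega(1))\prod_{i<j}e^{-U(\omega_i,\omega_j)}\prod_i\mathcal W(d\omega_i) \tag{7}$$

is a probability measure on $N$ paths. Its marginal at each time is $\Psi^2$.

Let $\rho_k=\frac{N!}{(N-k)!}\int\Psi^2\,dx_{k+1}\cdots dx_N$, with $\rho_k=0$ for $k>N$. We first prove a bound of Ruelle's type [13], starting from a differential inequality of the kind introduced in [14].

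**Lemma 1.** *There is $\bar\rho=C/\lambda$ such that $\rho_k\le\bar\rho^{\,k}$ for all $k$. For every $f\ge0$,*

$$\mathbb E\exp\sum_if(\omega_i)\le\exp\Big(\bar\rho\int(e^f-1)\,d\mathcal W\Big). \tag{8}$$

*Proof.* Multiply the Schrödinger equation by $\Psi$ and integrate over the last $N-k$ positions. Use $H_{N-k}\ge E_{N-k}\ge E_N-\mu k$, together with $v\ge\lambda w$ and $\Delta\Psi^2\ge2\Psi\Delta\Psi$. With $x=(x_1,\dots,x_k)$, this gives

$$\tfrac14\Delta\rho_k(x)\ge\lambda\sum_{i\le k}\int w_L(x_i-y)\,\rho_{k+1}(x,y)\,dy-\mu k\,\rho_k(x). \tag{9}$$

Let $F_k(x)$ be the integral of $\rho_k$ over the product of the balls of radius $1/2$ around $x_1,\dots,x_k$, and let $F_0=1$. Since $\Psi\in H^2$, the function $F_k$ is twice continuously differentiable. Two points in the same ball have $w=1$, so

$$\tfrac14\Delta F_k(x)\ge\lambda\sum_iF_{k+1}(x,x_i)-\mu kF_k(x).$$

At a maximum point $x$ of $F_k$, some $i$ therefore satisfies $F_{k+1}(x,x_i)\le(\mu/\lambda)F_k(x)$.

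Let $\hat x$ be $x$ with $x_i$ omitted. Consider the ordered $(k-1)$-tuples of distinct particles lying in the balls around $\hat x$. For each tuple, let $Z$ count the remaining particles in the ball around $x_i$. Summing over tuples and averaging, the quantities $1$, $Z$ and $Z(Z-1)$ give $F_{k-1}(\hat x)$, $F_k(x)$ and $F_{k+1}(x,x_i)$. The Schwarz inequality yields

$$F_k(x)^2\le F_{k-1}(\hat x)\,[F_{k+1}(x,x_i)+F_k(x)]\le(1+\mu/\lambda)\,F_{k-1}(\hat x)\,F_k(x).$$

By induction, $F_k\le(1+\mu/\lambda)^k$.

Inequality (9) also shows that $e^{\mu kt}e^{t\Delta/4}\rho_k$ is nondecreasing in $t$, so $\rho_k\le e^{\mu k}e^{\Delta/4}\rho_k$. The three-dimensional heat kernel is bounded by an integrable superposition of indicators of balls of radius $1/2$. Hence $\rho_k\le C^k\max F_k\le(C/\lambda)^k$.

Finally, drop from (7) all interactions involving $k$ given paths, and integrate out the others. Since $\|e^{-2H_{N-k}}\|\le e^{-2E_N+2\mu k}$, the $k$-path correlation function relative to $\mathcal W^{\otimes k}$ is at most $e^{2\mu k}\sup\rho_k$. Enlarge $\bar\rho$ accordingly, and expand $\prod_i[1+(e^{f(\omega_i)}-1)]$ to obtain (8). ∎

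Our second tool builds trial states by a measurement followed by a rearrangement. Let $\Phi\in H^1(\Lambda^N)$ be real and normalized, and let $X$ have density $\Phi^2$. Draw a variable $\zeta$ with conditional probability density $\chi_\zeta(X)^2$, where $\chi_\zeta$ is Lipschitz. Let $\zeta$ prescribe which particles are deleted, and a vector by which each of the others is shifted. We may also add new particles independently, in a real state $\varphi$. Call the resulting configuration $X'$, and its size $N'$.

**Lemma 2.** *With this notation,*

$$\Omega\le\tfrac12\|\nabla\Phi\|^2+\tfrac12\|\nabla\varphi\|^2+\tfrac12\,\mathbb E\int|\nabla\chi_\zeta|^2d\zeta+\mathbb E\,[\mathcal V(X')-\mu N'].$$

*Proof.* Fix $\zeta$ and the deleted positions. After the shifts, $\chi_\zeta\Phi\varphi$ is an unnormalized trial function for $H_{N'}-\mu N'\ge\Omega$. Integrate over the fixed variables, and use $\int|\nabla(\chi_\zeta\Phi)|^2d\zeta=|\nabla\Phi|^2+\Phi^2\int|\nabla\chi_\zeta|^2d\zeta$. ∎

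### 2.3 Crystalline order

We now propagate (6) from one scale to the next, in the spirit of Dyson's hierarchical argument [15]. The use of oscillating long-range potentials to favour periodic states is familiar from the classical van der Waals limit [16]. Here we cut the ground state into blocks and translate each block so that all their lattices agree. The cost is a surface energy, and the gain cannot exceed it.

**Lemma 3.** *For all $j\ge1$, one has $O_{j+1}\ge O_j-C\delta^{-1/2}s_{j-1}^{-1/8}$.*

*Proof.* Write $r=s_{j-1}$, so that $s_j=r^2$ and $t_{j+1}\ge\delta r^{-1/4}$. Let $O_\infty$ be the left side of (B). Translating $g_{s_k}$ by $y$ changes it by at most $C|y|/s_k$ in $L^1$. Hence

$$|O_k-O_\infty|\le CL/s_k. \tag{10}$$

This proves the lemma if $L<r^{3/2}$. Otherwise, divide $\Lambda$ into equal cubic blocks $b$, with centres $y_b$ and side $l\in[r^{3/2},2r^{3/2}]$.

*The trial state.* Choose a Lipschitz function $\vartheta$ that vanishes within distance 2 of the block boundaries and equals $\pi/2$ beyond distance 3. Independently for each particle, assign it to its block with probability $\sin^2\vartheta(x_i)$, and delete it otherwise. Let $X^\circ$ be the retained configuration, and $N_b$ the number of particles assigned to $b$. Put

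$$M_{b,a}=\sum_{i\text{ assigned to }b}e^{iG_a\cdot x_i}.$$

Next measure $\zeta_{b,a}=M_{b,a}+l\,\xi_{b,a}$, where the $\xi_{b,a}$ are independent standard complex Gaussians. The variable $\zeta$ consists of the assignments and these outcomes.

Shift the particles of block $b$ by a vector $\tau_b$ such that $e^{iG_a\cdot\tau_b}\zeta_{b,a}\ge0$ for $a=1,2,3$. This determines $\tau_b$ modulo $\mathcal L$, so we can take $|\tau_b|\le d/\sqrt2\le1$. The new block sums satisfy

$$\big|M'_{b,a}-|M_{b,a}|\big|\le2l\,|\xi_{b,a}|. \tag{11}$$

The one-body density of $\Psi$ is uniform, so at most $CN/l$ particles are deleted on average. The gradient term in Lemma 2 is at most $CN/l$ for the assignments, and $CN/l^2$ for the Gaussians. Since $v\ge0$, Lemma 2 with $\Phi=\Psi$ gives

$$\mathbb E\,\mathcal V(X^\circ)\le\mathbb E\,\mathcal V(X)\le\mathbb E\,\mathcal V(X')+CN/l. \tag{12}$$

We call an energy *negligible* if it is at most $Cr^{-1/2}L^3/\lambda$ in absolute value. The last term of (12) is negligible.

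*Short-range terms.* Consider $\lambda w$, $V$, and the terms of $\lambda u$ with index $k<j$. Their energy within each block is unchanged by the shifts. Particles of different blocks remain at distance at least 2, where (2) applies. Their interaction after the shift is thus at most $\lambda\bar v_L(x_i-x_{i'})$, in terms of the original positions, where

$$\bar v(x)=\sup_{|y-x|\le2}\Big[(1+|y|)^{-5}+6\sum_{k<j}t_kJ_{s_k}(y)\Big],\qquad\int|x|\,\bar v(x)\,dx\le Cr.$$

Two points with separation $x$ lie in different blocks for a fraction at most $C|x|/l$ of their positions. Since $\rho_2\le\bar\rho^2$, the mean increase in energy is at most $C\lambda\bar\rho^2L^3r/l$. This is negligible.

*Long-range terms.* For $k\ge j$, replace $J_{s_k,L}(x_i-x_{i'})$ by its value at the block centres, in both $X^\circ$ and $X'$. We have

$$\int\sup_{|y|\le4l}|J_{s_k}(x+y)-J_{s_k}(x)|\,dx\le Cl/s_k,$$

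so by Lemma 1 the total mean error is negligible. The energy of the term $(k,a)$ becomes

$$\tfrac12\lambda t_k\sum_{b,b'}J_{s_k,L}(y_b-y_{b'})\,\big(N_bN_{b'}-\mathrm{Re}\,M_{b,a}\overline{M_{b',a}}\big),$$

with $M'$ in place of $M$ for $X'$. By (11) and $\sum_bJ_{s_k,L}(y_b-y_{b'})\le Cl^{-3}$, replacing $M'$ by $|M|$ costs at most $C\lambda N/l^2$ on average. This too is negligible.

*The recursion.* Inequality (12) now reads

$$\sum_{k\ge j}\sum_at_k\,\mathbb E\sum_{b,b'}J_{s_k,L}(y_b-y_{b'})\big(|M_{b,a}||M_{b',a}|-\mathrm{Re}\,M_{b,a}\overline{M_{b',a}}\big)\le\frac{Cr^{-1/2}L^3}{\lambda^2}.$$

Every term is nonnegative. We keep only $k=j+1$ and our fixed $a$. Define

$$\bar m_k=\sum_bM_{b,a}\,g_{s_k,L}(\cdot-y_b),\qquad\tilde m=\sum_b|M_{b,a}|\,g_{s_{j+1},L}(\cdot-y_b).$$

The sum over $b,b'$ equals $\int(\tilde m^2-|\bar m_{j+1}|^2)$, which is at least $\int(\tilde m-|\bar m_{j+1}|)^2$. By the Schwarz inequality and (5),

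$$\mathbb E\int|\bar m_{j+1}|\ge\mathbb E\int\tilde m-C\delta^{-1/2}r^{-1/8}N.$$

Moreover $\int\tilde m=\sum_b|M_{b,a}|\ge\int|\bar m_j|$. Finally, for $k=j$ and $k=j+1$, the quantity $\mathbb E\int|\bar m_k|$ differs from $NO_k$ by at most $CN(1/l+l/s_j)\le CNr^{-1/2}$. The lemma follows. ∎

Summing over $j$, and using (10) at fixed $L$, we obtain $O_\infty\ge O_1-C\delta^{-1/2}s^{-1/8}$. The constant in (6) is absolute. Taking first $\mu$ and then $s$ large therefore proves (B).

### 2.4 World lines

To prove (C), we show that removing a particle near $x$, or near a distant point $y$, leaves statistically similar configurations. The two are related by a chain of particles, each of which takes the place of the next. Averaging over many chains hides the rearrangement.

We do not claim this general strategy as new. Peres and Sly [17] used it for independently perturbed lattices, and to our understanding a related one underlies [9]. No result of those papers is used below. We must handle a dense, strongly modulated state with an unbounded core and an interaction of infinite range.

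Divide $\Lambda$ into cubic *cells* $c$, with centres $y_c$ and side $R\in[R_0,2R_0]$, such that $L'=L/R$ is an integer. Each cell is *adjacent* to the 26 cells touching it. We write $|S|$ for the number of cells in a set $S$, and $1_S$ for the indicator of their union.

A random set of cells is *$p$-sparse* if it contains any given $S$ with probability at most $p^{|S|}$. A union of $k$ sets that are $p$-sparse is $kp^{1/k}$-sparse. To see this, assign each cell of $S$ to one of the $k$ sets, and note that some set receives at least $|S|/k$ cells.

By (2) and (3),

$$v(x)\le\lambda W(x)\quad\text{for }|x|\ge\varepsilon,\qquad W(x)=C(1+|x|)^{-3-1/16}. \tag{13}$$

The function $W$ is integrable, and changes by a bounded factor under a bounded translation.

**Lemma 4.** *There is $\alpha>0$, independent of $R$, $\lambda$, $V$ and $L$, such that for large $R_0$ the cells containing fewer than $2\alpha R^3/\lambda$ particles form an $e^{-\alpha R^3/\lambda}$-sparse set.*

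*Proof.* In each cell of $S$, let $f$ be the smaller of 1 and the distance to the cell boundary. Let $f=0$ elsewhere. Write $N(f)=\sum_if(x_i)$, and set

$$\mathcal Z=\mathbb E\,e^{-N(f)},\qquad\Phi=\mathcal Z^{-1/2}e^{-N(f)/2}\,\Psi.$$

The eigenvalue equation for $\Psi$ gives

$$\langle\Phi,(H_N-\mu N)\Phi\rangle=\Omega+\tfrac18\,\mathbb E_\Phi N(|\nabla f|^2).$$

Apply Lemma 2, deleting each particle with probability $\sin^2(\pi f/2)$. Insert droplets at all lattice sites in $S$ whose distance from the cell boundaries is at least 3. By (4), their contribution is at most $-R^3|S|/\lambda$ for large $\mu$ and $R_0$.

A retained particle has $f(x)<1$, so its distance from the droplets is at least 1. By (13), its interaction with them is at most $C(W_L*1_S)(x)$. We obtain

$$R^3|S|/\lambda\le C\,\mathbb E_\Phi[N(f)+N(h)],\qquad h=1_{\{f<1\}}\,(1_S+W_L*1_S).$$

Here $h\le C$. Since $W$ is integrable, $\int h\le o(R^3)\,|S|$ as $R\to\infty$, uniformly in $S$ and $L$. Jensen's inequality and (8) give

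$$\mathbb E_\Phi[N(f)+N(h)]\le\ln\frac{\mathbb E\,e^{N(h)}}{\mathcal Z}\le C\bar\rho\int h-\ln\mathcal Z.$$

Thus $\mathcal Z\le e^{-3\alpha R^3|S|/\lambda}$ for some $\alpha>0$ and large $R_0$. If every cell of $S$ has fewer than $2\alpha R^3/\lambda$ particles, then $N(f)\le2\alpha R^3|S|/\lambda$. Markov's inequality completes the proof. ∎

We now introduce large constants $B$, $n$ and $A$. The parameters will be fixed in the order

$$R_0,\quad B,\quad n,\quad\lambda,\quad A,\quad\varepsilon.$$

Increments of paths are measured in $\mathbb R^3$. Let $[\omega]=\sup_{t\ne t'}|\omega(t)-\omega(t')|/|t-t'|^{2/5}$. A path is *regular* if

$$|\omega(1)-\omega(-1)|\le R,\qquad\sup_t|\omega(t)-\omega(-1)|\le10R,\qquad[\omega]\le A.$$

In each cell where at least $\alpha R^3/\lambda$ regular paths start, *select* $n$ of them uniformly at random. We include this randomness in $\mathbb P$.

Let $c^+$ be the set of points within distance $11R$ of $c$. The cell $c$ is *good* if the following four conditions hold, and *bad* otherwise.

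- (a) At least $\alpha R^3/\lambda$ regular paths start in $c$.
- (b) The sum of $\lambda\int W_L(\omega_j(t)-y_c)\,dt$ over unselected paths is at most $B$.
- (c) At most $A$ unselected paths visit $c^+$, and each of them has $[\omega]\le A$.
- (d) At times $\pm1$, no two particles in $c^+$ are closer than $1/A$.

**Lemma 5.** *Let $p>0$. If $R_0$ and $B$ are large, independently of $\lambda$, and $A$ is large depending on $\lambda$, then the bad cells form a $p$-sparse set.*

*Proof.* It suffices to make each type of failure arbitrarily sparse. In (b) and (c) we may count all paths. We use (8) and Markov's inequality.

For (a), Lemma 4 leaves only the case in which at least $\alpha R^3/\lambda$ irregular paths start in each cell of $S$. Take $f$ to be the indicator of irregular paths starting in $S$. The probability is at most $\exp[(Cp_*-\alpha)R^3|S|/\lambda]$, where $p_*$ is the probability that a Brownian path is irregular and $C$ is independent of $R$. This suffices, since $p_*\to0$ as $R_0,A\to\infty$.

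For (b), take $f=\lambda\sum_{c\in S}\int W_L(\omega(t)-y_c)\,dt$. Then $f\le C$ and $\int f\,d\mathcal W\le C\lambda|S|$. The probability is at most $e^{(C-B)|S|}$.

For (c), let $m(\omega)$ count the cells $c\in S$ for which $\omega$ visits $c^+$. Let $\sigma$ be the volume of the $13R$-neighbourhood of the path in $\mathbb R^3$. Then $m\le\sigma$, and the integral of $m$ over the starting point is at most $\sigma|S|$.

All exponential moments of $\sigma$ are finite. Indeed, $\sigma\le CR^3(k+1)$, where $k$ counts successive displacements by $R$. Their durations are independent copies of a time $\tau_R>0$, so $k\ge k_0$ has probability at most $e^{2t}(\mathbb E\,e^{-t\tau_R})^{k_0}$ for every $t>0$.

Taking $f=m$ bounds the first failure in (c) by $e^{(C\bar\rho-A)|S|}$. Taking $f=t\,m\,1_{\{[\omega]>A\}}$ and using $e^f-1\le fe^f$ bounds the second by

$$\exp\Big(-t|S|+\bar\rho\,t\,|S|\;\mathbb E_{\rm Brownian}\big[\sigma e^{t\sigma}1_{\{[\omega]>A\}}\big]\Big).$$

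Choose $t$ large, and then $A$.

For (d), treat each time separately. Choose $S'\subset S$ with disjoint sets $c^+$ and $|S'|\ge|S|/C$. By Lemma 1, the probability is at most $(C\bar\rho^2R^3A^{-3})^{|S'|}$. ∎

We take for $p$ the absolute constant of Lemma 7 below, and fix $R_0$ and $B$. Constants may now depend on them, but not on $n$ or $A$ unless indicated.

Call the selected particles of good cells *active*, and all others *frozen*. Condition on all starting points, total displacements and regularity indicators, on the selection, and on the unselected paths. These data determine the good cells. Condition further on the selected paths of bad cells, and call all this information $\mathcal F$. By (7), the active paths have conditional law

$$\frac1Z\prod_{i<j}e^{-U(\omega_i,\omega_j)}\prod_ip_i(d\omega_i). \tag{14}$$

Here $p_i$ is the probability measure proportional to

$$1_{\rm regular}(\omega)\,\exp\Big(-\sum_{j\text{ frozen}}U(\omega,\omega_j)\Big)\,\beta_i(d\omega),$$

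and $\beta_i$ is the Brownian bridge with the endpoints of particle $i$. Let $h_i$ be the density of the midpoint $\omega(0)$ under $p_i$.

**Lemma 6.** *Suppose $n\lambda\le1$. There is $q>0$, independent of $n$, $\lambda$, $A$, $V$ and $L$, such that for large $A$ and then small $\varepsilon$:*

1. *$p_i\le q^{-1}\beta_i$ for every active $i$.*
2. *$\int\min(h_i,h_j)\ge q$ for active $i,j$ in adjacent cells.*
3. *If $i\ne j$ are active in cells $c,c'$, and $\omega'$ is any regular path with the endpoints of $j$, then*
$$\int(1-e^{-U(\omega,\omega')})\,p_i(d\omega)\le C\lambda W_L(y_c-y_{c'}).$$

*Proof.* Say that two paths *collide* if their distance falls below $\varepsilon$. Suppose that $[\omega],[\omega']\le A$, and that the paths are at least $1/A$ apart at times $\pm1$. For small $\varepsilon$, a collision can then occur only in $[-1+\tau,1-\tau]$, for some $\tau=\tau(A)>0$.

Cover this interval by a grid of spacing $\varepsilon^{5/2}$. A collision forces the distance to be at most $(1+2A)\varepsilon$ at a grid time. The bridge density is bounded at these times. For fixed $\omega'$, therefore,

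$$\beta_i(\omega\text{ is regular and collides with }\omega')\le C_A\,\varepsilon^{-5/2}\varepsilon^3=C_A\,\varepsilon^{1/2}. \tag{15}$$

By (c), at most $A+Cn$ frozen paths can collide with a regular path of particle $i$. By (c) and (d), estimate (15) applies to each of them. In the absence of collisions, (13) and (b) bound the total action with frozen paths by $C(B+n\lambda)\le C_1$.

Let $i$ belong to $c$ or to an adjacent cell. Restrict $\beta_i$ to paths that stay within $10R$ of their start. On the unit ball around $y_c$, the midpoint density of this restricted measure is at least a constant $q_1>0$. Indeed, the polygonal path through such a midpoint stays within $3R$ of the start, and fluctuations around it stay below $7R$ with probability at least $1/2$.

Discarding the paths with $[\omega]>A$ or with a collision removes mass at most $q_1/4$, if $A$ is large and $\varepsilon$ is small. Thus $h_i\ge e^{-C_1}(q_1-e_i)$ on that ball, where $e_i\ge0$ and $\int e_i\le q_1/4$. Likewise, the normalization of $p_i$ is at least $q=e^{-C_1}q_1/2$. This proves statements 1 and 2.

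For statement 3, use (13) and $1-e^{-U}\le U$ when there is no collision. Collisions are possible only if $|y_c-y_{c'}|\le25R$. They contribute at most $q^{-1}C_A\varepsilon^{1/2}$, which is absorbed by taking $\varepsilon$ small. ∎

The strength of the core does not enter any of these bounds.

### 2.5 Exchange chains

We first construct routes through good cells that rarely meet one another. The construction adapts the unpredictable paths of Benjamini, Pemantle and Peres [18] and of Häggström and Mossel [19].

Identify the cells with $(\mathbb Z/L'\mathbb Z)^3$. For $\kappa\ge0$, write

$$\kappa[\Gamma,\Gamma']=\sum_{b\in\Gamma,\,b'\in\Gamma'}\kappa(b-b')=\sum_z\kappa(z)\,|\Gamma\cap(\Gamma'+z)|.$$

Call a pair of cells *admissible* if $c'-c=(m,e)$, with $1\le m\le L'/3$, $e\in\mathbb Z^2$ and $|e|_\infty\le m/2$.

**Lemma 7.** *There are absolute constants $p,\theta>0$ with the following property. Let the bad set be $p$-sparse, and let $(c,c')$ be admissible. There is an event $\mathcal G$, determined by the bad set, with $\mathbb P(\mathcal G)\ge1/2$. On $\mathcal G$ there is a random self-avoiding route $\Gamma$ of adjacent good cells from $c$ to $c'$, such that two conditionally independent copies satisfy*

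$$\mathbb E\big[1_{\mathcal G}\,e^{\kappa[\Gamma,\Gamma']}\big]\le2\qquad\text{whenever }\kappa\ge0,\ \sum\kappa\le\theta.$$

*Proof.* Take $c=0$.

*A route ignoring bad cells.* Let $\xi_{j,k}$ be independent and uniform on $[-1,1]^2$. For integers $t\ge0$, put

$$\Xi(t)=\frac1{20}\sum_{0\le t'<t}\ \sum_{j\ge0}2^{-j/4}\,\xi_{j,\lfloor t'/2^j\rfloor}.$$

Each coordinate changes by less than $1/2$ per step. The cells

$$\big(t,\ \lfloor te/m+\Xi(\min(t,m-t))\rfloor\big),\qquad0\le t\le m,$$

therefore form a route $\Gamma_0\subset[-m,m]^3$ from $c$ to $c'$.

The interval $[t,t+k)$ contains a dyadic interval of length $2^j>k/4$. The corresponding $\xi$ is independent of $\Xi(0),\dots,\Xi(t)$, and enters $\Xi(t+k)$ with coefficient $2^{3j/4}/20$. The conditional density of $\Xi(t+k)$ is thus at most $Ck^{-3/2}$, which is summable in $k$.

Prescribe one unit square for each $t$, and let $Y$ count the times at which $\Xi(t)$ lies in its square. Successive conditioning gives $\mathbb E\binom Yk\le C^k$, with $C$ absolute. Hence

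$$\mathbb E\,e^{4\theta Y}=\sum_k(e^{4\theta}-1)^k\,\mathbb E\binom Yk\le2$$

for a small absolute $\theta\le1$.

A translate of a second route $\Gamma_0'$ has at most one cell for each value of $t$. Apply the last bound to each half of $\Gamma_0$, and use the Schwarz inequality. We find $\mathbb E\exp(2\theta|\Gamma_0\cap(\Gamma_0'+z)|)\le2$ for every $z$. By convexity,

$$\mathbb E\,e^{\kappa[\Gamma_0,\Gamma_0']}\le2\qquad\text{whenever }\sum\kappa\le2\theta. \tag{16}$$

*Detours.* Lift the bad set periodically to $\mathbb Z^3$. Let $\mathcal G$ be the event that every bad cluster on the torus has fewer than $L'$ cells, and that no lifted cluster contains or encloses $c$ or $c'$. The first condition ensures that lifted clusters are finite and project injectively.

At most $71^k$ connected sets of $k$ cells contain a given cell, and at most $k\,71^k$ contain or enclose it. Hence, for small $p$,

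$$1-\mathbb P(\mathcal G)\le L'^3(71p)^{L'}+2\sum_kk\,(71p)^k\le\tfrac12.$$

For a finite connected set, the adjacent cells in the infinite component of its complement form a connected set. This is Lemma 2 of [20], applied to our adjacency graph, whose cycles are generated by triangles.

On $\mathcal G$, we may therefore replace the part of the route between its first and last visits to a bad cluster by a path along that cluster's outer boundary, which consists of good cells. Repeat until no bad cell remains, project to the torus, and erase loops. This defines $\Gamma$.

*Intersections.* Let $\mathcal B$ be the bad set. Let $\mathcal B_z$ consist of the cells in or adjacent to $\mathcal B\cup(\mathcal B+z)$. As a union of 54 translates of $\mathcal B$, it is $p'$-sparse with $p'=54p^{1/54}$. By construction,

$$|\Gamma\cap(\Gamma'+z)|\le|\Gamma_0\cap(\Gamma_0'+z)|+\sum_I|I|,$$

where $I$ runs over the clusters of $\mathcal B_z$ that meet both $\Gamma_0$ and $\Gamma_0'+z$.

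Expand $\prod_I[1+(e^{\theta|I|}-1)]$ as a sum over families of disjoint connected sets. By sparseness, its mean for fixed $\Gamma_0,\Gamma_0'$ is at most $\exp\kappa'[\Gamma_0,\Gamma_0'+z]$, where

$$\kappa'(b-b')=\sum_{\text{connected }I\ni b,b'}(3p')^{|I|}.$$

For small $p$, one has $\sum\kappa'\le\sum_kk\,(213p')^k\le\theta$. Then (16) gives $\mathbb E[1_{\mathcal G}\exp(\theta|\Gamma\cap(\Gamma'+z)|)]\le2$ for every $z$. Convexity completes the proof. ∎

Choose one of the $n$ active particles in each cell of $\Gamma$, uniformly and independently. This gives a *chain* $\pi=(i_0,\dots,i_\ell)$.

Given $\mathcal F$ and $\pi$, we couple two path configurations. Every active particle has a *real* path $\omega_i$, and every particle of the chain also has a *ghost* path $\omega_i'$. Start from the following independent variables.

- For $k=1,\dots,\ell$, take the pair $(\omega'_{i_{k-1}},\omega_{i_k})$. Draw a common midpoint with density proportional to $\min(h_{i_{k-1}},h_{i_k})$. Then draw the two paths independently from $p_{i_{k-1}}$ and $p_{i_k}$, conditioned on that midpoint.
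- Draw $\omega_{i_0}$, $\omega'_{i_\ell}$ and the real paths off the chain from their own laws $p_i$.

Weight this law by $e^{-U}$ for every pair of real paths, every pair of ghosts, and every pair consisting of a ghost and a real path off the chain. Divide by the normalization $Z_\pi$, and call the result $Q_\pi$.

The *ghost configuration* is obtained by replacing the real paths of the chain by their ghosts. At time zero, the real configuration without $i_0$ and the ghost configuration without $i_\ell$ occupy exactly the same points. The construction is symmetric under reversing the chain and exchanging the two configurations.

Let $D_\pi$ be the density of the real configuration under $Q_\pi$, relative to (14).

**Lemma 8.** *If $n\lambda$ is small, there is a deterministic $\kappa\ge0$ with $\sum\kappa\le C(n^{-1}+n^2\lambda)$ such that, for chains chosen independently along $\Gamma$ and $\Gamma'$,*

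$$\mathbb E\,[D_\pi D_{\pi'}\mid\mathcal F,\Gamma,\Gamma']\le e^{\kappa[\Gamma,\Gamma']}.$$

*Proof.* Give each cell $n+2$ *sites*. In a good cell, the first $n$ sites carry the real paths. A paired ghost is placed on the site of the real path whose midpoint it shares. The unpaired final ghosts of $\pi$ and $\pi'$ occupy the two extra sites of their cell. Unused sites are inert. The *sites of a chain* are those of its real paths and of its final ghost.

Each site carries at most two paths, and these do not interact with each other. By statement 2 of Lemma 6, each path has marginal density at most $q^{-1}$ relative to its law $p_i$, before the weights are applied.

Multiplying the expressions for $D_\pi$ and $D_{\pi'}$ and integrating against (14) gives $ZZ_{\pi\pi'}/(Z_\pi Z_{\pi'})$. Here $Z_{\pi\pi'}$ is the integral with one set of real paths and both sets of ghosts. Ghosts of different chains do not interact.

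At a site common to both chains, the real path carries two density factors. Bound their product by $q^{-2}$. Drop all weights involving the two ghosts on that site, which can only increase the integral, and integrate those ghosts out. Thus

$$Z_{\pi\pi'}\le q^{-2|\pi\cap\pi'|}\,\tilde Z,$$

where in $\tilde Z$ each common site carries only a real path, with law $p_i$.

Each of $Z$, $Z_\pi$, $Z_{\pi'}$ and $\tilde Z$ is now the mean of $\prod_{\{i,j\}}\phi_{ij}$ over independent site variables, with pair factors $0\le\phi_{ij}\le1$. By statement 3 of Lemma 6, the mean of $1-\phi_{ij}$ over either variable, with the other fixed, is at most

$$k_{ij}=C\lambda W_L(y_{c(i)}-y_{c(j)}),\qquad\sum_jk_{ij}\le Cn\lambda,$$

where $c(i)$ is the cell of site $i$.

Expand the product in powers of $\phi_{ij}-1$. This gives a gas of disjoint sets $I$ of at least two sites. The activity of $I$ is the mean of $\sum\prod(\phi_{ij}-1)$, summed over connected graphs on $I$. By Penrose's tree-graph inequality [21], the absolute value of this graph sum is at most the sum of $\prod|\phi_{ij}-1|$ over trees on $I$. Integrating the leaves successively bounds the activity by

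$$\bar z(I)=\sum_{\text{trees on }I}\ \prod_{\text{edges}}k_{ij}.$$

Cayley's formula for the number of trees gives

$$\sum_{I\ni i,\ |I|=k}\bar z(I)\le\frac{k^{k-2}}{(k-1)!}\,(Cn\lambda)^{k-1}.$$

We use the following standard convergence criterion ([22], Theorem 5.4). Suppose the activities are bounded by $y(I)$, and $\sum_{I\ni i}y(I)e^{|I|}\le\theta'\le1$ for every $i$. Then the partition function is nonzero, and the Mayer series of its logarithm converges absolutely. The terms whose support contains a given site have total absolute value at most $\theta'$.

The criterion holds with $y(I)=\bar z(I)e^{|I|}$ and $\theta'=Cn\lambda$. Let $k^*_{ij}$ be the absolute sum, with activities $\bar z$, of the terms whose support contains both $i$ and $j$. The extra factors $e^{|I|}$ dominate the size of the support, so $\sum_jk^*_{ij}\le Cn\lambda$. Summing $k^*_{ij}$ over the sites of two cells gives a deterministic, translation-invariant kernel $\kappa_0$ with $\sum\kappa_0\le Cn^2\lambda$.

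Now consider $\ln Z+\ln\tilde Z-\ln Z_\pi-\ln Z_{\pi'}$. A term avoiding the sites of $\pi'$ has the same value for $\tilde Z$ as for $Z_\pi$, and the same value for $Z$ as for $Z_{\pi'}$. It therefore cancels, as does any term avoiding the sites of $\pi$. Consequently

$$\frac{Z\tilde Z}{Z_\pi Z_{\pi'}}\le e^{4\kappa_0[\Gamma,\Gamma']}.$$

Finally, in each common cell the two chains choose the same particle with probability $1/n$. The mean of $q^{-2|\pi\cap\pi'|}$ is thus at most $\exp(|\Gamma\cap\Gamma'|/nq^2)$. Take $\kappa=4\kappa_0+(nq^2)^{-1}1_{\{0\}}$. ∎

### 2.6 One-body density matrix

Choose $n$ large and then $\lambda$ small, so that $\sum\kappa\le\theta$ and $n\le\alpha R^3/\lambda$. Then fix $A$ and $\varepsilon$ as required above.

For an admissible pair $(c,c')$, sample $\mathcal F$ conditioned on $\mathcal G$, then a route and a chain, and finally $Q_\pi$. Call this probability law $Q$. Its real configuration has density

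$$D=\mathbb P(\mathcal G)^{-1}\,1_{\mathcal G}\,\mathbb E_\pi D_\pi$$

relative to $\mathbb P$, where $\mathbb E_\pi$ averages over the route and the chain. Lemmas 7 and 8 give $\mathbb E D^2\le8$. By symmetry, the same bound holds for the ghost configuration.

Let $x=\omega_{i_0}(0)\in c^+$ and $y=\omega'_{i_\ell}(0)\in c'^+$. Let $X$ be the common unordered configuration of the other $N-1$ particles at time zero. We write $dX$ for the image of Lebesgue measure on $\Lambda^{N-1}$, and put $\nu(x,X)=N\Psi(x,X)^2$.

For a function $F(x,X)\ge0$, let $F_i$ be its value at time zero when particle $i$ is singled out. Given all paths, any particle is selected with probability at most $n\lambda/(\alpha R^3)\le C\lambda$, since $n$ is now fixed. The particle $i_0$ is selected, so

$$\mathbb E_QF(x,X)\le\mathbb E\Big[D\Big(\sum_{i\text{ selected}}F_i^2\Big)^{1/2}\Big]\le\Big(C\lambda\iint F^2\,\nu\,dx\,dX\Big)^{1/2}.$$

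By duality, $(x,X)$ has a density $Q_1$, and likewise $(y,X)$ has a density $Q_2$. These satisfy

$$\int a_k(X)\,dX\le C\lambda,\qquad a_k(X)=\int\frac{Q_k(x,X)^2}{\nu(x,X)}\,dx\qquad(k=1,2). \tag{17}$$

They have the same marginal density $Q_0(X)$.

Given all other variables, $\omega_{i_0}$ has the law $p_{i_0}$, reweighted by factors $e^{-U}\le1$. By Lemma 6, the normalization is at least $1-Cn\lambda\ge1/2$, and the midpoint density is bounded. Hence $Q_1(x,X)\le CQ_0(X)$, and similarly for $Q_2$.

Put $I_1(X)=\int_{c^+}\sqrt{\nu(x,X)}\,dx$, and define $I_2$ in the same way with $c'^+$. Hölder's inequality gives

$$Q_0=\int Q_k\,dx\le CQ_0^{1/3}\int Q_k^{2/3}\,dx\le CQ_0^{1/3}\,a_k^{1/3}\,I_k^{2/3}.$$

Thus $Q_0^2\le Ca_kI_k^2$ for $k=1,2$, and so $Q_0\le C(a_1a_2)^{1/4}(I_1I_2)^{1/2}$. Integrate over $X$, apply Hölder's inequality again, and use (17). We obtain $1\le C\lambda^{1/2}(\int I_1I_2\,dX)^{1/2}$, that is,

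$$\int_{c^+}\int_{c'^+}\gamma(x,y)\,dy\,dx\ge\frac1{C\lambda}. \tag{18}$$

This bound does not depend on the distance between the cells.

A fixed positive fraction of all pairs of cells is admissible, and each point belongs to a bounded number of the sets $c^+$. Since $\gamma\ge0$, summing (18) gives $N_0\ge L^3/(C\lambda)$. Together with (5), this proves (C) and completes the proof of the Theorem. ∎

### 2.7 Yukawa and hard cores

The two conditions of Sec. 1 can now be violated at once.

**Corollary.** *Let $\delta$ be smaller than a certain absolute constant, and take the other parameters as in the Theorem. For all sufficiently small $r_0>0$, the potential*

$$v(x)=\lambda\Big[w(x)+u(x)+\frac{2\,e^{-|x|/r_0}}{r_0^2\,|x|}\Big] \tag{19}$$

*is positive and integrable, diverges at the origin, and has $\hat v(k)>0$ for every $k$. Its ground states satisfy (A), (B) and (C).*

*Proof.* The Yukawa term is square integrable, and it satisfies (2) for small $r_0$. The Theorem therefore applies.

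The transform of the barrier is $\hat w(k)=4\pi(\sin k-k\cos k)/k^3$. Use $|\hat w|\le4\pi/3$ for $k\le2$, and $|\sin k-k\cos k|\le\sqrt{1+k^2}$ for $k\ge2$. This gives $(1+k^2)|\hat w|\le20\pi/3$.

By (3), $(1+k^2)|\hat u|\le\|(1-\Delta)u\|_1\le C\delta$, with $C$ absolute. The last term in brackets in (19) has transform $8\pi/(1+r_0^2k^2)$. For $r_0\le1$, therefore,

$$\hat v(k)\ge\frac{\lambda}{1+k^2}\Big(\frac{4\pi}3-C\delta\Big)>0.\qquad∎$$

Nonintegrable cores are covered by a limit. Let $V$ be any even measurable function with values in $[0,\infty]$ that satisfies (2). Examples are a hard sphere of diameter $\varepsilon$, or an $|x|^{-12}$ repulsion with a small coefficient.

The Theorem applies to $\min(V,m)$, uniformly in $m$. At fixed $L$, a subsequence of the corresponding ground states has constant $N$, and converges weakly in $H^1$ and strongly in $L^2$ as $m\to\infty$. By lower semicontinuity of the energy, the limit is a ground state for $V$. The observables in (B) and (C) are bounded, so this ground state also satisfies (A), (B) and (C).

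## 3 Conclusions

We have shown that soft-sphere bosons with an arbitrarily weak tail have a supersolid droplet crystal as their exact ground state in the thermodynamic limit. The phase survives a sufficiently narrow inner core of any strength. For this model, that proves the robustness suggested by the simulations of [8].

It follows that neither a bounded core nor a negative Fourier component is necessary for supersolidity. For the potential (19), Gross–Pitaevskii theory has a uniform ground state at every density [7], whereas the exact ground state is a crystal. The Fourier transform measures the integral of the core, which can stay fixed as the core shrinks. The ground state is sensitive to the cost of avoiding the core, which tends to zero.

The result has several limits. It concerns three dimensions and zero temperature, whereas the simulations that motivated it were two-dimensional. It establishes a condensate and Bragg peaks, but does not compute a superfluid fraction. The parameter thresholds are not quantitative. Finally, the proof of crystalline order uses the anisotropic tail (3), so the Fourier conjecture remains open if it is restricted to exactly isotropic potentials. The proof of (C) also holds for $\delta=0$, so in the isotropic case only crystalline long-range order remains to be proved.
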